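\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{algthm}[theorem]{Algebraic theorem}
\newtheorem{geothm}[theorem]{Geometric theorem}
\newtheorem{fundprop}[theorem]{Fundamental proposition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Isom}{\operatorname{Isom}}

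\begin{document}

\title{On homogeneous pseudo-Riemannian manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Zeghib's classification of homogeneous space-times of finite volume to every signature. All homogeneous pseudo-Riemannian manifolds of finite volume are built from a lattice in a group with a bi-invariant metric and a homogeneous space of a compact group. A Lie algebra acts faithfully and transitively on such a manifold if and only if it has an invariant scalar product and its simply connected group has a lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=G/H$ be a homogeneous pseudo-Riemannian manifold of finite volume. If the metric is definite, the isometry group is compact. If it is Lorentzian, Zeghib \cite{Zeg} showed that non-compactness of the connected isometry group has only two sources, $SL(2,\R)$ and the twisted Heisenberg groups, and he reconstructed $M$ from them. These groups have two features in common: a bi-invariant metric and a lattice.

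We prove that the same two features account for all examples, whatever the signature.

Manifolds are smooth and connected. A \emph{scalar product} is a non-degenerate symmetric bilinear form. It has signature $(p,q)$, and \emph{index} $p$, if it has $p$ negative and $q$ positive squares. A Lie algebra is \emph{quadratic} if it has an invariant scalar product, and \emph{of compact type} if it is the Lie algebra of a compact group.

\subsection{Examples}

\subsubsection{Bi-invariant case}
If $G$ has a bi-invariant metric and $\Gamma$ is a lattice, then $G/\Gamma$ is homogeneous of finite volume. This applies to all semisimple groups, and to many groups which are solvable or of mixed type, such as $SU(2)\ltimes su(2)^*$.

\subsubsection{Twisted products}\label{twisted}
Write a Levi decomposition $\cG=(\cK\times\cL)\ltimes\cR$, where $\cK$ is compact semisimple and $\cL$ has no compact factor. Put
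\[
\cG_s=\cL\ltimes\cR,\qquad \cD=[\cG,\cG_s].
\]
Both are ideals, and $\cD$ is the smallest ideal for which $\cG/\cD$ is of compact type.

\begin{definition}
A Lie algebra is \emph{pure} if it has no non-zero direct factor of compact type. A symmetric form on $\cG$ is \emph{essentially bi-invariant} if it equals $\kappa+\beta$, where $\kappa$ is invariant and $\beta(\cD,\cG)=0$.
\end{definition}

The second term is adapted from \cite{Zeg}. Every $\cG$ is a product $\cS\times\cC$ with $\cS$ pure and $\cC$ of compact type. By the Krull--Schmidt theorem, $\cS$ is unique up to isomorphism; we call it the \emph{pure part} of $\cG$. The algebras $\cG$ and $\cS$ have the same ideal $\cD$. We write $\cZ$ for the centre of $\cS_s$.

Consider the following data.
\begin{itemize}
\item[(a)] A simply connected group $S$ with pure Lie algebra $\cS$, and a closed subgroup $\Lambda$ which contains a lattice of $S$ and whose Lie algebra $\cW$ lies in $\cZ$.
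\item[(b)] An essentially bi-invariant scalar product $m$ on $\cS$, invariant under $\Ad(\Lambda)$.
\item[(c)] A homogeneous space $L$ of a compact connected group $C$, with a locally free action of $\Lambda$ commuting with $C$.
\item[(d)] A $C$-invariant $\cZ$-valued $1$-form $\eta$ on $L$, such that $\lambda^*\eta=\Ad(\lambda)\eta$ for $\lambda\in\Lambda$ and $\eta(w(y))=w$ for $w\in\cW$, $y\in L$.
\item[(e)] A $C\times\Lambda$-invariant symmetric $2$-tensor $r$ on $L$, whose kernel is the tangent space to the $\Lambda$-orbits.
\end{itemize}
Let $\theta=s^{-1}ds$ be the Maurer--Cartan form of $S$. On $S\times L$ put
\begin{equation}\label{metric}
m(\theta+\eta,\theta+\eta)+r.
\end{equation}
The free and proper action $(s,y)\mapsto(s\lambda^{-1},\lambda y)$ of $\Lambda$ multiplies $\theta+\eta$ by $\Ad(\lambda)$, so it preserves \eqref{metric}. The kernel of \eqref{metric} consists of the vectors $(-w,w(y))$, $w\in\cW$, which are those tangent to this action. We thus obtain a metric on the quotient $S\times_\Lambda L$, homogeneous under $S\times C$.

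Its volume is finite. Indeed, if $\Gamma\subset\Lambda$ is a lattice of $S$, then $(S\times L)/\Gamma$ has a finite $S\times C$-invariant measure, and the image of this measure must be proportional to the volume. We call $S\times_\Lambda L$ a \emph{twisted product}.

When $\Lambda$ is discrete and $\eta=0$, this is a quotient of a metric product. When $\cS$ is a twisted Heisenberg algebra, $\cZ$ is its centre, and we find the amalgams along a circle of \cite{Zeg}, differently normalised. In general $\cZ$ need not be central in $\cS$. For instance, the simply connected examples of \cite{BGZ2} arise from $S=SU(2)\ltimes\R^3$ and $\Lambda=\R^3$.

\subsection{Classification}

Beyond the Lorentzian case, the known results are due to Baues, Globke and Zeghib. If a solvable group acts transitively, $M$ is of the bi-invariant kind \cite{BG}. In general, the form induced on $\cG$ by the metric is $\cG_s$-invariant, and its restriction to $\cG_s$ is $\cG$-invariant \cite[Theorem A]{BGZ1}. That paper lists the possible algebraic models in index at most $2$, and leaves open which of them occur. It also shows that their splitting properties fail from index $3$ on. The simply connected case is treated in \cite{BGZ2}, and the pseudo-Hermitian case in \cite{BGZ3}, where the general homogeneous problem is described as intractable. Geodesic completeness was proved by Marsden \cite{Mar} for compact $M$.

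Here is the general answer.

\begin{theorem}\label{main}
Let $M$ be a homogeneous pseudo-Riemannian manifold of finite volume and of any signature. Then $M$ is geodesically complete. Its algebra of Killing fields is a product $\cS\times\cC$, with $\cS$ pure, such that:
\begin{itemize}
\item[(i)] $\cC$ is the Lie algebra of a compact normal subgroup $C$ of $\Isom(M)^\circ$;
\item[(ii)] $\cS$ acts locally freely with non-degenerate orbits, and has an invariant scalar product with the signature of these orbits;
\item[(iii)] the simply connected group $S$ of $\cS$ has a lattice.
\end{itemize}
\end{theorem}

\begin{theorem}[Classification]\label{classification}
The homogeneous pseudo-Riemannian manifolds of finite volume are exactly the twisted products $S\times_\Lambda L$.

For a given $M$, one can take $S$ and $C$ as in Theorem \ref{main}, and for $L$ an orbit of $C$. Then $\Lambda$ contains a lattice $\Gamma$ of $S$ which centralises $\Lambda^\circ$, is cocompact in $\Lambda$, and is such that $\Gamma\Lambda^\circ$ has finite index in $\Lambda$. The manifold $M$ is compact if and only if $S/\Gamma$ is.
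\end{theorem}

The conditions found on the group are also sufficient.

\begin{theorem}\label{list}
\begin{itemize}
\item[(i)] A Lie algebra $\cG$ is that of a transitive group of isometries of a manifold of finite volume and index $\le p$ if and only if it has an invariant scalar product of index $\le p$ and its simply connected group has a lattice.
\item[(ii)] A pure algebra $\cS$ is the pure part of the full Killing algebra of a homogeneous manifold of finite volume and signature $(p,q)$ if and only if $S$ has a lattice and $\cS$ has an invariant scalar product of signature $(p',q')$ with $p'\le p$ and $q'\le q$.
\end{itemize}
Both statements also hold for compact manifolds and cocompact lattices.
\end{theorem}

So listing the groups in a given signature is equivalent to listing the quadratic groups with lattices. In index at most $2$ the latter are known, and we obtain an answer to the question of \cite{BGZ1}.

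Let $k\in\{1,2\}$, and let $\psi\colon\R^k\to so(E)$ be a representation on a space $E$ with a scalar product. Give $\R^k\oplus E\oplus(\R^k)^*$ the non-zero brackets
\[
[t,v]=\psi(t)v,\qquad [v,w]=\langle\psi(\cdot)v,w\rangle\in(\R^k)^*.
\]
For non-zero linear forms $\mu_1,\dots,\mu_d$ on $\R^k$, define three families.
\begin{itemize}
\item $\cO_k(\mu)$: here $E=\C^d$ and $\psi=\operatorname{diag}(i\mu_j)$.
\item $\cO'_2(\mu)$: add to $\cO_2(\mu)$ a vector $e$, with $[t_1,t_2]=e$, $[t_2,e]=t_1^*$, $[e,t_1]=t_2^*$, where $t_1,t_2$ is the standard basis of $\R^2$.
\item $\cO_h(\mu)$: here $k=1$, $E=\R^{1,1}\oplus\C^d$ and $\psi(t)=\operatorname{diag}(t,-t,i\mu_j(t))$.
\end{itemize}
In the first family we require the $\mu_j$ to span $(\R^k)^*$. In the other two, $d=0$ is allowed.

\begin{corollary}\label{two}
The pure parts of the Killing algebras of homogeneous manifolds of finite volume and index $\le2$ are exactly:
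\begin{itemize}
\item[(i)] $0$, $sl(2,\R)$ and $sl(2,\R)\times sl(2,\R)$;
\item[(ii)] $\cO_1(\mu)$, $sl(2,\R)\times\cO_1(\mu)$, $\cO_2(\mu)$ and $\cO_2'(\mu)$, where the $\mu_j$ generate a discrete subgroup of $(\R^k)^*$;
\item[(iii)] $\cO_h(\mu)$, where the characteristic polynomial of $\exp\psi(\tau)$ has integer coefficients for some $\tau\ne0$.
\end{itemize}
Each of them occurs on a compact manifold.
\end{corollary}

In index $1$ there remain $0$, $sl(2,\R)$ and the twisted Heisenberg algebras $\cO_1(\mu)$, as in \cite{Zeg}. There the corresponding subgroup of $\Isom(M)$ is moreover stated to be closed. We recover this for compact $M$.

\begin{proposition}\label{closed}
In Theorem \ref{main}, suppose that $M$ is compact and that $\cZ$ is central in $\cS$. (The second condition always holds in index $\le2$.) Then $\cS$ can be chosen tangent to a closed subgroup of $\Isom(M)$.
\end{proposition}

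I do not know whether the condition on $\cZ$ can be removed. Compactness cannot.

\begin{remark}
Let $S=\widetilde{SL(2,\R)}$, and let $\Lambda$ be the preimage of a torsion-free non-uniform lattice of $PSL(2,\R)$. That lattice is free, so $\Lambda=F\times\langle z\rangle$, where $z$ generates the centre of $S$. Let $F$ act trivially on $L=S^1$, and let $z$ act by an irrational rotation. Then $S\times_\Lambda L$ is a homogeneous Lorentz manifold of finite volume, on which $z$ acts as this rotation. The only subalgebra $sl(2,\R)$ of its Killing algebra therefore generates a non-closed group with infinite centre. Thus the clause ``finite cover of $PSL(2,\R)$'' in \cite{Zeg} requires $M$ to be compact.
\end{remark}

\subsection{Ingredients of the proof}

Let a connected group $G$ act isometrically on $M$. Each point $x$ gives a symmetric form $b_x(X,Y)=\langle X(x),Y(x)\rangle$ on $\cG$. The Lorentzian proof integrates these forms and controls the result by causality. We keep the individual forms, and use only the following property of a symmetric form $b$ on $\cG$.

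\smallskip\noindent\textbf{Condition $(*)$.} \emph{The orbit of $b$ under the adjoint group is bounded.}

\begin{fundprop}[\cite{BGZ3}]\label{fund}
If $M$ has finite volume, every $b_x$ satisfies $(*)$.
\end{fundprop}

The algebraic work is to find all solutions of $(*)$. The lattice then comes from the action of $\Lambda$ on $L$, which takes place in a compact group.

\subsection{An algebraic result}

\begin{algthm}\label{alg}
Let $b$ be a symmetric form on a real Lie algebra $\cG=\cS\times\cC$, with $\cS$ pure and $\cC$ of compact type.
\begin{itemize}
\item[(i)] The form $b$ satisfies $(*)$ if and only if it is essentially bi-invariant.
\item[(ii)] Suppose that $b=\kappa+\beta$ is essentially bi-invariant and that its kernel contains no non-zero ideal. Then $b$ and $\kappa$ are non-degenerate on $\cS$, with the same signature. Moreover $\cZ\subset\cD$, and the $b$-orthogonal of $\cD$ is $\cZ\times\cC$. In particular, $\cG$ is quadratic.
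\end{itemize}
\end{algthm}

\subsection{A geometric result}

Part of Theorem \ref{main} does not need transitivity.

\begin{geothm}\label{geo}
Let a connected group $G$ act faithfully and isometrically on a manifold of finite volume. Then every $b_x$ is essentially bi-invariant. If the orbit of $x$ is non-degenerate and of maximal dimension, then Theorem \ref{alg}(ii) applies to $b_x$. In that case $\cG$ is quadratic, and $X\mapsto X(x)$ maps $\cS$ injectively onto a non-degenerate subspace.
\end{geothm}

In the Lorentzian classification \cite{AS,Zeg}, every algebra that acts at all also acts on a homogeneous space-time of finite volume. One might hope that Theorem \ref{list} governs non-transitive actions in the same way in every index. This is false from index $2$ on. We do not classify those actions in general, but the two-step nilpotent case already shows the difference.

\begin{theorem}\label{nil}
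Let $\cG$ be two-step nilpotent and let $p\ge1$. Then $\cG$ is the Lie algebra of a group of isometries of some manifold of finite volume and index $p$ if and only if
\[
\dim[\cG,\cG]\le p(p+1)/2.
\]
For $p=1,3,7$ the manifold can be taken compact. If the manifold is homogeneous, then $\dim[\cG,\cG]\le p$.
\end{theorem}

\emph{The use of the map $x\mapsto b_x$ goes back to Zimmer \cite{Zim} and Gromov \cite{Gro}. Lemma \ref{radical} below is, for forms satisfying $(*)$, Theorem A of \cite{BGZ1}, whose solvable case is in \cite{BG}; we give a short proof. The maps of Lemma \ref{skew} are the skew pairings of \cite{BGZ1}, determined there for $so(3)$. That the isotropy algebra centralises $\cG_s$ was proved in \cite{BGZ2}.}

\section{Condition $(*)$}

Proposition \ref{fund} is obtained in \cite{BGZ3} from the theory of invariant measures for algebraic groups. Here is a direct argument.

The functions $x\mapsto b_x(X,Y)$ span a finite-dimensional $G$-invariant space $F$ of continuous functions. Put $N(f)=\int_M\min(1,|f|)$. This function on $F$ is finite, continuous, $G$-invariant, positive away from $0$, and non-decreasing along rays. Let $\varepsilon>0$ be its minimum on the unit sphere of some norm. Then $\{N<\varepsilon\}$ is an invariant neighbourhood of $0$ contained in the unit ball. So the orbits of $G$ in $F$ are bounded, and $b_{gx}$ is a bounded function of $g$. Since $b_{gx}=b_x(\Ad(g)^{-1}\cdot,\Ad(g)^{-1}\cdot)$, this is $(*)$. \qed

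\section{Beginning of the proof of the algebraic theorem}

The algebra $\cG$ acts on symmetric forms by
\[
(Xc)(Y,Z)=-c([X,Y],Z)-c(Y,[X,Z]).
\]
Expanding, one finds for every symmetric $c$ that
\begin{equation}\label{cyclic}
(Xc)(Y,Z)+(Yc)(Z,X)+(Zc)(X,Y)=0.
\end{equation}
Let $b$ satisfy $(*)$, and let $V$ be the span of its orbit. The adjoint group is bounded in $GL(V)$, so it preserves a Euclidean structure on $V$.

\subsection*{The radical}

\begin{lemma}\label{radical}
The ideal $\cG_s$ acts trivially on $V$. Consequently the restriction to $\cG_s$ of any $c\in V$ is $\cG$-invariant.
\end{lemma}

\begin{proof}
The image of $\cG$ in $so(V)$ is of compact type. So $\cL$ acts trivially and the image of $\cR$ is central. Let $X\in\cR$ and $a\ne0$, and let $E=\{c\in V\otimes\C: Xc=ac\}$. This space is $\cG$-stable.

We apply \eqref{cyclic} three times, each time to all $c\in E$. The triple $(X,X,X)$ gives $c(X,X)=0$. In particular $(Yc)(X,X)=0$, so the triple $(X,X,Y)$ gives $c(X,Y)=0$. In particular $(Yc)(Z,X)=(Zc)(X,Y)=0$, so the triple $(X,Y,Z)$ gives $c(Y,Z)=0$.

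Thus $E=0$. Being skew-symmetric with no non-zero eigenvalue, $X$ acts by zero. The last assertion is \eqref{cyclic} with $Y,Z\in\cG_s$.
\end{proof}

\subsection*{The compact factor}

\begin{lemma}\label{skew}
Let $U$ be a finite-dimensional module over a compact semisimple algebra $\cK$, with no non-zero invariant vector. Let $\phi\colon U\to\cK^*$ be linear, with $\phi(Xu)(X)=0$ for all $X\in\cK$ and $u\in U$. Then
\[
\phi(Xu)(Z)=-\phi(u)([X,Z])\qquad(X,Z\in\cK,\ u\in U).
\]
\end{lemma}

\begin{proof}
Give the simply connected group $K$ a bi-invariant Riemannian metric. To $u\in U$ attach the $1$-form $\alpha_u(kZ)=\phi(k^{-1}u)(Z)$ on $K$. By hypothesis, $\alpha_u$ is constant on the velocity of each geodesic $t\mapsto k\exp tZ$. So it is dual to a Killing field.

By Cartan's theorem on symmetric spaces \cite[Ch.~V, Theorem 4.1]{Hel}, the Killing fields of $K$ form the direct sum of the left-invariant and the right-invariant fields. The map $u\mapsto\alpha_u$ is equivariant for left translations, and $U$ has no trivial quotient. Hence the left-invariant component of $\alpha_u$ vanishes, and $\alpha_u$ is right-invariant. This means that $\phi(k^{-1}u)(Z)=\phi(u)(\Ad(k)Z)$. Differentiating at the identity gives the result.
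\end{proof}

\subsection*{Pure algebras}

\begin{lemma}\label{pure}
If $\cS$ is pure, the centraliser of $\cS_s$ in $\cS$ is $\cZ$, and $\cZ\subset\cD$.
\end{lemma}

\begin{proof}
Write $\cS=(\cK\times\cL)\ltimes\cR$. The centraliser is an ideal, so it is the sum of its intersections with $\cK\times\cL$ and with $\cR$. The first intersection is an ideal of $\cK$ commuting with $\cS_s$. It is therefore a direct factor of $\cS$, hence zero. So the centraliser is $\cZ$.

Now $\cZ=[\cK,\cZ]\oplus\cZ^{\cK}$, and the first summand lies in $\cD$. The second is central in $\cS$. A central element outside $[\cS,\cS]$ would span a direct factor, so $\cZ^\cK\subset[\cS,\cS]\cap\cS_s=(\cK+\cD)\cap\cS_s=\cD$.
\end{proof}

\section{Proof of the algebraic theorem}

\subsection{The decomposition}
An essentially bi-invariant form satisfies $(*)$, since the adjoint group acts on $\cG/\cD$ through a compact group.

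Conversely, let $b$ satisfy $(*)$. Write $V=V^\cK\oplus U$ with $U=\cK V$, and accordingly $b=\kappa+\beta$. By Lemma \ref{radical}, $\kappa$ is $\cG$-invariant, and all $c\in U$ vanish on $\cG_s\times\cG_s$. It remains to show that they vanish on $\cD\times\cK$.

Fix $Y\in\cG_s$, and put $\phi(c)=c(Y,\cdot)|_\cK$ for $c\in U$. Since $Yc=0$, the identity \eqref{cyclic} for $(X,X,Y)$ gives $\phi(Xc)(X)=0$ for $X\in\cK$. By Lemma \ref{skew}, $(Xc)(Y,Z)=-c(Y,[X,Z])$ for $X,Z\in\cK$. In other words, $c([X,Y],Z)=0$. So $c$ vanishes on $[\cK,\cG_s]\times\cK$.

For $Y,Y'\in\cG_s$ and $Z\in\cK$, the $\cG_s$-invariance of $c$ gives $c([Y,Y'],Z)=-c(Y',[Y,Z])=0$. As $\cD=[\cK,\cG_s]+[\cG_s,\cG_s]$, this proves (i).

\subsection{Non-degeneracy}
The forms $\kappa+t\beta$, $t\in\R$, all agree on $\cD\times\cG$. So $\cD$ has the same orthogonal $\cD^\perp$ for all of them. Moreover $\ker\kappa\cap\cD$ is an ideal contained in $\ker b$, hence is zero.

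For $X,Z\in\cG$ and $Y\in\cG_s$ we have $\kappa(X,[Y,Z])=\kappa([X,Y],Z)$. Thus $X\in\cD^\perp$ if and only if $[X,\cG_s]\subset\ker\kappa\cap\cD=0$. By Lemma \ref{pure}, $\cD^\perp=\cZ\times\cC$ and $\cZ\subset\cD$.

Let $X\in\cS$ be orthogonal to $\cS$ for $\kappa+t\beta$. Then $X\in\cD^\perp\cap\cS=\cZ\subset\cD$. So $X$ is also orthogonal to $\cC$, and $X\in\ker\kappa\cap\cD=0$. Hence $\kappa+t\beta$ is non-degenerate on $\cS$ for every $t$, and its signature does not depend on $t$. Finally $\cC$ is quadratic, and therefore so is $\cG$. \qed

\section{Proof of the geometric theorems}

\subsection{Local freeness}
We write $\cG(x)=\{X(x):X\in\cG\}$. Recall that a Killing field $X$ is determined by $X(x)$ and the skew endomorphism $\nabla X(x)$.

\begin{lemma}\label{rank}
Let $\cG$ be a space of vector fields, and let $\dim\cG(x)$ be maximal. If $X\in\cG$ vanishes at $x$, the image of $\nabla X(x)$ lies in $\cG(x)$.
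\end{lemma}

\begin{proof}
Choose $X_i\in\cG$ giving a basis of $\cG(x)$. Near $x$ we have $X=\sum f_iX_i$ with $f_i$ smooth and $f_i(x)=0$. So $\nabla X=\sum df_i\otimes X_i$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geo}]
The first assertion follows from Proposition \ref{fund} and Theorem \ref{alg}(i). Suppose that the orbit of $x$ is non-degenerate and of maximal dimension. Then $\ker b_x$ is the isotropy algebra of $x$. Let $X$ belong to an ideal contained in it. This field vanishes along the orbit, so $\nabla X(x)$ kills $\cG(x)$. By skew-symmetry its image lies in $\cG(x)^\perp$, and by Lemma \ref{rank} it lies in $\cG(x)$. Hence $\nabla X(x)=0$ and $X=0$. So Theorem \ref{alg}(ii) applies.
\end{proof}

From now until \S\ref{occur}, $M$ has finite volume and $G\subset\Isom(M)$ is a connected transitive Lie subgroup. Theorem \ref{geo} then applies at every point, which gives Theorem \ref{main}(ii).

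\subsection{Completeness}
We adapt the argument of \cite{Mar}. By Lemma \ref{radical}, the forms $b_x$, $x\in M$, make up one orbit of the compact group $K$. So they form a compact family of constant rank.

Let $\gamma\colon[0,a)\to M$ be a geodesic, with $a<\infty$. The linear form $\nu(X)=\langle X(\gamma(t)),\gamma'(t)\rangle$ on $\cG$ does not depend on $t$. By transitivity, the equation $b_{\gamma(t)}(X_t,\cdot)=\nu$ has solutions, and they satisfy $X_t(\gamma(t))=\gamma'(t)$. Take the solution of least norm, for a fixed Euclidean norm on $\cG$. It is smooth in $t$ and bounded.

The solution of $g'=X_tg$, $g(0)=1$, has bounded speed for a right-invariant Riemannian metric, so it stays in a compact subset of $G$. Since $\gamma(t)=g(t)\gamma(0)$, the velocity $\gamma'(t)$ stays in a compact subset of $TM$. Hence $\gamma$ extends. In particular all Killing fields of $M$ are complete.

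\subsection{The compact subgroup}\label{compact}
Let $(X_i)$ be a basis of $\cG$. By transitivity, $\sum X_i\otimes X_i$ is dual to a Riemannian metric on $M$. The identity component of the centre of $G$ preserves this metric. Let $T$ be its closure in the Riemannian isometry group. Then $T$ acts properly, commutes with $G$, and preserves the original metric. If $T$ were not compact, some open set would have infinitely many disjoint translates, all of the same volume. So $T$ is a torus.

Replace $G$ by $GT$. This only adds an abelian direct factor to $\cG$, and changes nothing when $G=\Isom(M)^\circ$. The centre of $\cG$ is now the Lie algebra of $T$.

Write $\cG=\cS\times\cK_0\times\cA$, with $\cS$ pure, $\cK_0$ compact semisimple and $\cA$ abelian. We may replace $\cA$ by any complement of the centre of $\cS$ in the centre of $\cG$. Since rational subspaces are dense, we may take $\cA$ tangent to a subtorus of $T$. Then $\cC=\cK_0\times\cA$ is tangent to a compact connected normal subgroup $C$. This proves Theorem \ref{main}(i).

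\subsection{Structure}
The group $S\times C$ acts transitively on $M$. Fix an orbit $L$ of $C$, and put $\Lambda=\{s\in S:sL=L\}$. This is a closed subgroup. It acts on $L$ locally freely and commutes with $C$. Its Lie algebra $\cW$ consists of the fields of $\cS$ tangent to $L$ at one point, or equivalently at all points.

The map $S\times L\to M$, $(s,y)\mapsto sy$, is a surjective submersion. Since $S$ permutes the $C$-orbits, its fibres are the $\Lambda$-orbits. So $M=S\times_\Lambda L$ as a manifold.

For $y\in L$, the scalar product $m=b_y|_\cS$ does not depend on $y$, because $C$ commutes with $S$. It is therefore $\Ad(\Lambda)$-invariant, and it is essentially bi-invariant by Theorem \ref{geo}.

Since $\cS(y)$ is non-degenerate, each $u\in T_yL$ can be written uniquely as
\[
u=\eta(u)(y)+u^\perp,\qquad \eta(u)\in\cS,\quad u^\perp\perp\cS(y).
\]
Put $r(u,u)=\langle u^\perp,u^\perp\rangle$. The invariance properties (d) and (e) of \S\ref{twisted} follow from uniqueness, and so does $\eta(w(y))=w$ for $w\in\cW$.

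Now $T_yL=\cC(y)$ is orthogonal to $\cD(y)$. Hence $\eta(u)\in\cD^\perp\cap\cS=\cZ$, and in particular $\cW\subset\cZ$. The map $u\mapsto u^\perp$ is onto the non-degenerate space $\cS(y)^\perp$, so the kernel of $r$ is $T_yL\cap\cS(y)=\cW(y)$.

Finally, the vector $(sX,u)$ at $(s,y)$ is sent to $s_*(X(y)+u)$, whose square is
\[
m(X+\eta(u),X+\eta(u))+r(u,u).
\]
This is \eqref{metric}. Only the lattice remains to be found.

\subsection{The lattice}

\begin{lemma}\label{lattice}
Let $\Lambda$ be a second countable Lie group, and $\rho\colon\Lambda\to Q$ a homomorphism with injective differential to a compact Lie group. Then $\Lambda$ has a discrete cocompact subgroup $\Gamma$ of finite covolume, which centralises $\Lambda^\circ$ and is such that $\Gamma\Lambda^\circ$ has finite index.
\end{lemma}

\begin{proof}
We may assume that $\rho(\Lambda)$ is dense and, passing to finite index, that $Q$ is connected. The image of $d\rho$ is then an ideal. It is the product of some simple factors and a central subspace $\mathcal I$.

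Map $Q$ to the product of the adjoint groups of these simple factors. Map it also to the torus $Q/[Q,Q]$, and keep $\dim\mathcal I$ circle coordinates whose differentials are independent on $\mathcal I$. Composing with $\rho$, we obtain a homomorphism $\chi\colon\Lambda\to Q_1$ with bijective differential, where $Q_1$ is compact and connected.

Its kernel $\Gamma$ is discrete and normal, so it centralises $\Lambda^\circ$. Since $\chi(\Lambda^\circ)=Q_1$, we have $\Lambda=\Gamma\Lambda^\circ$ and $\Lambda/\Gamma\cong Q_1$.
\end{proof}

If $L=C/C_0$, the diffeomorphisms of $L$ commuting with $C$ form the compact group $N_C(C_0)/C_0$. The action of $\Lambda$ on $L$ is a homomorphism to this group, with injective differential. Let $\Gamma$ be given by the lemma.

The projection $M\to S/\Lambda$ is $S$-equivariant with fibre $L$. It sends the volume to a finite invariant measure. Since $\Lambda/\Gamma$ also has a finite invariant measure, $\Gamma$ is a lattice in $S$ \cite[Lemma 1.6]{Rag}. As $L$ and $\Lambda/\Gamma$ are compact, $M$ is compact exactly when $S/\Gamma$ is. Theorems \ref{main} and \ref{classification} are proved. \qed

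\subsection{The algebras that occur}\label{occur}
We prove Theorem \ref{list}. The preceding arguments apply to any transitive $G$, and give the necessity in (ii). For the necessity in (i), add to $\kappa|_\cS$ a positive definite invariant form on the factor of compact type, and multiply $\Gamma$ by a lattice in the abelian factor. For the sufficiency in (i), take the quotient of the simply connected group by a lattice.

For the sufficiency in (ii), let $M$ be the product of $S/\Gamma$ and a flat torus of signature $(p-p',q-q')$. Let $\cG'=\cS'\times\cC'$ be its full Killing algebra, with ideal $\cD'$. We must show that $\cS'\cong\cS$.

The image of $\cS$ in $\cG'/\cD'$ is of compact type, so $\cD\subset\cD'$. The ideal $\cS\cap\cC'$ of $\cS$ thus meets $\cD$ trivially, and so it commutes with $\cS_s$. By Lemma \ref{pure} it lies in $\cD$, hence is zero. So $\cS$ embeds in $\cS'$.

Let $Y$ be a translation field of the torus. Its dual $1$-form $Y^\flat$ is parallel. For $X\in\cG'$, the function $Y^\flat(X)$ has parallel differential $L_XY^\flat$, so it is affine along geodesics. It is bounded, by $(*)$ and homogeneity. By completeness it is constant. Since $Y^\flat$ is closed, it therefore vanishes on $[\cG',\cG']$. Hence
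\[
\cD(x)\subset\cD'(x)\subset\cS(x).
\]
By Theorem \ref{alg}(ii), $\cD(x)$ contains its orthogonal in the non-degenerate space $\cS(x)$. The same then holds for $\cD'(x)$. So the kernel of the metric on $\cD'(x)$ has dimension $\dim\cS-\dim\cD'$. Computed inside $\cS'(x)$, this dimension is $\dim\cS'-\dim\cD'$. Therefore $\dim\cS=\dim\cS'$. \qed

\subsection{Index two}
We prove Corollary \ref{two}. A pure quadratic algebra is an orthogonal product of indecomposable ones, each of index at least $1$. The indecomposable algebras of index $1$ or $2$ which are not of compact type are known \cite{Med,BK,KO}: each is isomorphic to $sl(2,\R)$, $\cO_1(\mu)$, $\cO_2(\mu)$, $\cO_2'(\mu)$ or $\cO_h(\mu)$, and only the first two can have index $1$. A product of two algebras $\cO_1$ is an $\cO_2$. By Theorem \ref{list}, it remains to decide which groups have lattices.

The group $\widetilde{SL(2,\R)}$ has cocompact lattices. When the Levi factor has no compact ideal, a lattice meets the radical in a lattice \cite{Wan}. So only the solvable groups matter, and their lattices are cocompact. The criteria for these are due to Medina--Revoy \cite{MR} and Kath \cite{Kat}. We check them in the form stated.

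A lattice in a solvable group meets the nilradical in a lattice, and projects to a lattice of the quotient \cite[Chapter III]{Rag}. Its elements thus act on the nilradical with integral characteristic polynomials. This gives the condition in (iii). In case (ii), the eigenvalues $e^{i\mu_j(t)}$ are then roots of unity, by Kronecker's theorem. So the $\mu_j$ take values in $2\pi\mathbf Q$ on a lattice of $\R^k/\bigcap\ker\mu_j$, and they generate a discrete group.

Conversely, in case (ii) choose a lattice $\Delta\subset\R^k$ on which all $\mu_j$ take values in $2\pi\Z$. Setting $[t,v]=0$ for $v\in\C^d$ gives a nilpotent algebra. After rescaling each factor $\C$, it has rational structure constants in a basis extending a basis of $\Delta$. So its group has a lattice lying over $\Delta$. The preimages of $\Delta$ in the nilpotent group and in $S$ are isomorphic, so $S$ has a lattice too.

In case (iii), the semisimple map $B=\exp\psi(\tau)$ preserves a lattice of $E$. The $B$-invariant alternating forms make up a rational subspace. So $\omega=\langle\psi(1)\cdot,\cdot\rangle$ is close to a rational invariant form $\omega(P\cdot,\cdot)=\omega(P^{1/2}\cdot,P^{1/2}\cdot)$, where $P$ is close to the identity and commutes with $B$. Hence $B$ preserves a lattice on which $\omega$ is integral. This gives a $B$-invariant lattice in the Heisenberg group, and so a lattice in $S$. \qed

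\subsection{Closedness}
We prove Proposition \ref{closed}. The ideal $\cZ$ is totally isotropic. In index $\le2$ it has dimension $\le2$, so the compact semisimple part of $\cS$ acts trivially on it, and $\cZ$ is central.

Let $G=\Isom(M)^\circ$, let $H$ be an isotropy group, and keep the notation of \S\ref{compact}. The Lie algebra of $H$ lies in $\cD^\perp=\cZ\times\cA\times\cK_0$, and it meets the centre $\cZ\times\cA$ trivially. So Lemma \ref{lattice} applies to the adjoint action of $H$ on $\cK_0$. It gives a cocompact lattice $\Gamma'$ in $G$.

We use asymptotic cycles \cite{Sch} on $N=G/\Gamma'$, with its invariant probability measure. A closed $1$-form $\alpha$ on $N$ defines a character $\ell_\alpha(X)=\int_N\alpha(X)$ of $\cG$, which depends only on the class of $\alpha$. Every character arises in this way, from a $G$-invariant closed form. If $\alpha$ has integer periods, the integral of $\ell_\alpha$ along a loop $g_t$ in $G$ is the period of $\alpha$ on the loops $g_tx$. So $\ell_\alpha$ integrates to a homomorphism $G\to\R/\Z$.

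These integral characters span all characters, and $\cA\cap[\cG,\cG]=0$. Choose some whose restrictions form a basis of $\cA^*$. Intersect the kernels of the corresponding homomorphisms with the centraliser of $\cK_0$. We obtain a closed normal subgroup whose Lie algebra is complementary to $\cC$, and we take this algebra as $\cS$. \qed

\subsection{Degenerate orbits}
We prove Theorem \ref{nil}.

\emph{The bounds.} Since $\cG$ is solvable, each $b_x$ is invariant by Lemma \ref{radical}. Since $[\cG,\cG]$ is central, $[\cG,\cG](x)$ is then totally isotropic, of dimension $k\le p$. Take $x$ with $k$ maximal. By Lemma \ref{rank}, a field of $[\cG,\cG]$ vanishing at $x$ has its derivative in $\bigwedge^2\big([\cG,\cG](x)\big)$. So $\dim[\cG,\cG]\le k+k(k-1)/2\le p(p+1)/2$.

If $M$ is homogeneous, $[\cG,\cG]$ lies in the ideal $\cD$ of the Killing algebra, since nilpotent algebras of compact type are abelian. This ideal acts locally freely, so $\dim[\cG,\cG]=k\le p$.

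\emph{The construction.} Let $\Sigma$ be the open unit ball of $\R^p$ or, for $p=1,3,7$, the round sphere $S^p$. In both cases $\Sigma$ has a coframe $(\theta_i)$ of Killing $1$-forms, with dual frame $(e_i)$. Its space of Killing $1$-forms has dimension $p(p+1)/2$. A form $\sum f^i\theta_i$ is Killing exactly when
\begin{equation}\label{killing}
e_jf^i+e_if^j=0\quad\text{for all }i,j.
\end{equation}
Identify $[\cG,\cG]$ with a space of Killing $1$-forms. Let $X_1,\dots,X_n$ be a basis of a complement of $[\cG,\cG]$, and write $[X_a,X_b]=\sum f^i_{ab}\theta_i$.

Put $U=\R^{p+1}\otimes\R^n$ and $E=U\oplus U^*$, with the symplectic form
\[
\omega\big((q,\pi),(q',\pi')\big)=\pi(q')-\pi'(q).
\]
Let $N$ be a compact quotient of the Heisenberg group of $(E,\omega)$. It has a coframe $(dv,\alpha)$, where $dv$ is a closed $E$-valued form and $d\alpha(\xi,\xi')=-\omega(dv(\xi),dv(\xi'))$. On $M=\Sigma\times N^p$ consider the metric
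\[
g=2\sum_i\theta_i\alpha_i+h(dv,dv),\qquad dv=(dv_1,\dots,dv_p).
\]
Here $h$ is a Euclidean product on $E^p$, depending on the point of $\Sigma$, to be chosen. The metric $g$ has index $p$.

Given $\phi\colon\Sigma\to E^p$ and $f\colon\Sigma\to\R^p$, let $\xi(\phi,f)$ be the field tangent to $N^p$ with $dv_i(\xi)=\phi^i$ and $\alpha_i(\xi)=f^i$. It is complete, and
\[
[\xi(\phi,f),\xi(\phi',f')]=\xi\big(0,(\omega(\phi^i,\phi'^{\,i}))_i\big).
\]
Cartan's formula gives
\[
\tfrac12L_\xi g=\sum_i\theta_i\,df^i+\sum_i\theta_i\big(h(e_i\phi,dv)-\omega(\phi^i,dv_i)\big).
\]
So $\xi(0,f)$ is Killing when $f$ satisfies \eqref{killing}. To represent $X_a$ by $\xi(\phi_a,0)$, we need independent maps $\phi_a$ such that
\begin{equation}\label{need}
\omega(\phi^i_a,\phi^i_b)=f^i_{ab},\qquad h(e_i\phi_a,w)=\omega(\phi^i_a,w_i)\quad\text{for all }w\in E^p.
\end{equation}

Let $\iota\colon\Sigma\to\R^{p+1}$ be $y\mapsto(1,y)$ for the ball, and the inclusion for the sphere. Put $q_a=\iota\otimes\varepsilon_a$, where $(\varepsilon_a)$ is the standard basis of $\R^n$. At each point the vectors $q_b$, $e_jq_b$ form a basis of $U$. For a constant $c$, define $\pi^i_a\colon\Sigma\to U^*$ by
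\[
\pi^i_a(q_b)=\tfrac12f^i_{ab},\qquad \pi^i_a(e_jq_b)=c\,\delta_{ij}\delta_{ab},
\]
and put $\phi^i_a=(q_a,\pi^i_a)$. The first equation of \eqref{need} holds. Moreover
\[
P_{ia,jb}:=\omega(\phi^i_a,e_j\phi^i_b)
=\pi^i_a(e_jq_b)+\pi^i_b(e_jq_a)-e_j\big(\pi^i_b(q_a)\big)
=2c\,\delta_{ij}\delta_{ab}+\tfrac12e_jf^i_{ab}.
\]
The last term is skew in $(a,b)$, and skew in $(i,j)$ by \eqref{killing}. So the matrix $P$ is symmetric. It is positive definite everywhere if $c$ is large.

Consequently $E^p$ is the direct sum of the span of the vectors $e_j\phi_b$ and the common kernel of the forms $w\mapsto\omega(\phi^i_a,w_i)$. Declare these two subspaces orthogonal. Define $h$ by the Gram matrix $P$ on the first, and by a fixed Euclidean product of $E^p$ on the second. Then the second equation of \eqref{need} holds.

We have embedded $\cG$ in the complete Killing fields of $M$. For the sphere, $M$ is compact. For the ball, all the data extend smoothly to the closed ball, so the volume is finite. \qed

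\end{document}
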